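\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\NN}{\mathbb N}
\newcommand{\Ad}{\mathbb A}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\Xh}{\widehat X}
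\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\op}{\mathrm{op}}
\newcommand{\fa}{\mathrm{fa}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\title{Homotopy classification of equivariant little disks operads}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{quote}
\begin{center}\textbf{Abstract}\end{center}
Let $G$ be a finite group that is abelian, or nilpotent of odd order. We prove that two representations of $G$ have equivalent little disks operads, in the genuine equivariant sense, if and only if their unit spheres are $G$-homotopy equivalent. In particular, the operad does not determine the representation, even up to equivariant homeomorphism. We also find all the finite groups whose representations are determined by their little disks operads. The equivalences are integral, and are obtained by gluing a Galois symmetry to a rational formality map.
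\end{quote}
\tableofcontents

\section{Introduction}

The little disks operads describe the operations carried by iterated loop spaces \cite{May}, and there is one of them in each dimension. In the presence of a finite group $G$, the dimension is replaced by an orthogonal representation $V$. The resulting operad $\cD_V$ in $G$-spaces acts on $V$-fold loop spaces \cite{GM}, and its algebras are the basic examples of equivariant multiplicative structures that are only partially commutative \cite{Hill,Jur}.

The appropriate notion of equivalence for such operads was isolated by Blumberg and Hill \cite{BH}. A map of $G$-operads is a \emph{graph equivalence} if, in each arity $k$, it is a weak equivalence on the fixed points of every subgroup of $G\times\Sigma_k$ that meets $\Sigma_k$ trivially. These fixed points are the spaces of norm operations. They are the basic data in the genuine operads of Bonventre and Pereira \cite{BP1}, in the parametrized $\infty$-operads of Nardin and Shah \cite{NS}, and in the model categories of simplicial parametrized operads constructed by Marc \cite{Marc}.

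The first question to ask of such a homotopy theory is which of the standard examples are equivalent. If $V$ is replaced by an infinite-dimensional universe, one obtains an $N_\infty$-operad, and the answer is known: these operads are classified by indexing systems \cite{BH,BP1,Rub}. The question is of a different nature in finite dimensions, where the spaces of operations are configuration spaces and are far from contractible.

There are two evident bounds. Isomorphic representations have isomorphic operads. In the other direction, the space of binary operations of $\cD_V$ is equivalent to the unit sphere $S(V)$, so that equivalent operads have $G$-homotopy equivalent spheres. For free representations of cyclic groups, the gap between these bounds is the gap between the isometry classification and the homotopy classification of lens spaces. Configuration spaces are known to distinguish some homotopy equivalent lens spaces \cite{LS}, and $\cD_V$ contains all the equivariant configuration spaces of $V$ together with their compositions. One might therefore expect $\cD_V$ to remember $V$. We show that, for a large class of groups, its equivalence class depends only on $S(V)$.

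\subsection{Main results}

We call two $G$-operads \emph{equivalent}, and write $\simeq$, if they are connected by a zigzag of graph equivalences. Our main theorem is the following classification.

\begin{thmintro}[Theorem \ref{thm:main}]\label{A}
Let $G$ be a finite nilpotent group whose Sylow $2$-subgroup is abelian, and let $V$ and $W$ be real representations of $G$. The following are equivalent:
\begin{enumerate}
\item the $G$-operads $\cD_V$ and $\cD_W$ are equivalent;
\item the spheres $S(V)$ and $S(W)$ are $G$-homotopy equivalent;
\item the genuine $G$-spectra $\Sigma^\infty S^V$ and $\Sigma^\infty S^W$ are equivalent.
\end{enumerate}
\end{thmintro}

No localization or stabilization is involved in (1). The theorem holds as stated in each of the models mentioned above (Remark \ref{rem:models}). In particular, under condition (2), the $\infty$-categories of $\cD_V$-algebras and of $\cD_W$-algebras agree in every $G$-symmetric monoidal $\infty$-category.

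For example, let $\lambda$ be a faithful character of $C_7$. The four-dimensional representations $\lambda\oplus\lambda$ and $\lambda^2\oplus\lambda^4$ have equivalent little disks operads. They are not isomorphic, and hence not even equivariantly homeomorphic, since the group has odd order \cite{HP,MR}.

The equivalences all come from one exchange relation, which is valid for every finite group.

\begin{thmintro}[Theorem \ref{thm:general}]\label{B}
Let $G$ be a finite group, let $\lambda\colon N\to\CC^\times$ be a character of a subgroup, and let $a,b,k$ be integers prime to the order of $\lambda$. For every representation $U$ of $G$,
\[
\cD_{U\oplus\Ind_N^G(\lambda^{a}\oplus\lambda^{bk})}\simeq\cD_{U\oplus\Ind_N^G(\lambda^{ak}\oplus\lambda^{b})}.
\]
\end{thmintro}

This settles, for all finite groups, whether the operad determines the representation.

\begin{corintro}[Corollary \ref{cor:determine}]
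For a finite group $G$, the implication $\cD_V\simeq\cD_W\Rightarrow V\cong W$ holds for all $V$ and $W$ if and only if every real representation of $G$ has a rational-valued character.
\end{corintro}

It also shows that the phenomenon found in \cite{LS} disappears, for any number of points, after multiplying by a line.

\begin{corintro}[Corollary \ref{cor:lens}]
If $L$ and $L'$ are homotopy equivalent lens spaces, then $\Conf_k(L\times\RR)$ and $\Conf_k(L'\times\RR)$ are $\Sigma_k$-homotopy equivalent for every $k$.
\end{corintro}

Here is the idea of the proof of Theorem \ref{B}. The operad of a character $\lambda$ is built from complements of complex hyperplane arrangements. An automorphism $\sigma$ of $\CC$ therefore identifies its profinite completion with that of the operad of $\sigma\lambda$. This map is not integral, since its degree on the circle is the cyclotomic character of $\sigma$. On a sum of two conjugate characters we apply $\sigma$ to one summand and $\sigma^{-1}$ to the other, so that the degrees cancel. What remains is an obstruction in a group of adelic automorphisms. We show that it comes from a commutator, and that commutators are killed by an Eckmann--Hilton argument, because the two summands can be rotated into each other.

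\subsection{Structure of the paper}

In Section \ref{sec2}, we encode $\cD_V$ by a diagram of spaces for which direct sums and induction are computed by finite colimits. In Section \ref{sec3}, we construct the Galois symmetries of the diagram of a character. In Section \ref{sec4}, we prove that this diagram is formal and carry out the arithmetic gluing. In Section \ref{sec5}, we deduce the results stated above.

\subsection{Related work}

The homotopy classification of representation spheres is classical; see Kawakubo \cite{Kaw} and tom Dieck \cite[Chapter 9]{tD}. The equivalence of (2) and (3) in Theorem \ref{A}, and the arithmetic of Subsection \ref{sub:nil}, belong to that theory. What is new is the implication from (2) to (1). Earlier comparisons between the operads of different representations that we know of concern universes, as in \cite{BH,Ait}. Juran's recognition principle \cite{Jur} implies that the theory of \emph{grouplike} $\cD_V$-algebras in $G$-spaces depends only on $S^V$, but it does not compare the operads.

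The use of Galois symmetries and of the arithmetic square goes back to Sullivan's proof of the Adams conjecture \cite{Sul74}. Boavida de Brito and Horel \cite{BdBH} let the Grothendieck--Teichm\"uller group act on completed little disks operads of higher dimension through a two-dimensional factor, using the product formula of Boavida de Brito and Weiss \cite{BdBW}; see also \cite{BCH} for equivariant formality. Our product $\boxtimes$ is an elementary equivariant relative of that formula and of Dunn's additivity theorem \cite{Dunn}. The deduction of formality from weights follows Sullivan \cite{Sul77}, Petersen \cite{Pet}, and Cirici and Horel \cite{CH}. The descent of formality is modelled on \cite{GNPR} and on Kaledin's criterion \cite{Kal}. We include proofs in the form needed here. A homotopy invariance result for a covering space of the configuration space of two points in a product is due to Raptis and Salvatore \cite{RS}.

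\subsection{Notations and conventions}

Groups are finite, and representations are finite-dimensional and orthogonal. A \emph{character} $\lambda\colon G\to\CC^\times$ is also regarded as a real representation of dimension two. The space $\cD_V(k)$ consists of $k$-tuples of embeddings $v\mapsto rv+c$, with $r>0$, of the open unit disk of $V$ into itself, with disjoint images. The map $\cD_V(k)\to\Conf_k(V)$ recording the centres is a $(G\times\Sigma_k)$-homotopy equivalence \cite[Section 1.1]{GM}.

We write $\cS$ for the $\infty$-category of spaces, and $\CAlg_R$ for that of commutative algebras in the derived $\infty$-category $D(R)$. Complexes are graded cohomologically. We put $\Ad=\Zh\otimes\QQ$, and we denote the cyclotomic character, which is surjective, by $\chi\colon\Aut(\CC)\to\Zh^\times$.

\section{Marked forests}\label{sec2}

\subsection{The diagram of a representation}

We begin by replacing little disks with convex hulls, and by allowing some of them to overlap.

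\begin{definition}
A \emph{forest} is a finite poset $T$ in which the elements above any given element form a chain. Every non-maximal $s\in T$ has a \emph{parent} $p(s)$, and the \emph{depth} $d(s)$ is the number of elements strictly above $s$. Two distinct elements with the same parent are \emph{siblings}. The \emph{block} of an ordered pair $(s,t)$ of siblings is $T_{\le s}\times T_{\le t}$.

If $G$ acts on $T$, a \emph{marking} is a symmetric $G$-invariant subset $A\subseteq T\times T$ that is a union of blocks. We denote by $\cI_G$ a skeleton of the category of marked $G$-forests $(T,A)$. Its morphisms $f\colon(T',A')\to(T,A)$ are the equivariant order-preserving maps with $f(A')\subseteq A$.
\end{definition}

The blocks are pairwise disjoint. Their union is the set of incomparable pairs that have a common upper bound. A morphism $f$ sends each block of $A'$ into a single block of $A$. Consequently, if $B\subseteq A$ is a union of blocks, then so is $f^*B=A'\cap f^{-1}(B)$.

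\begin{definition}
For a map $x\colon T\to V$, let $\hull_x(s)$ be the convex hull of $\{x_{s'}\mid s'\le s\}$. Inside the vector space $\Map^G(T,V)$, consider the open subsets
\begin{align*}
X_V(T,A)&=\{x\mid \hull_x(s)\cap\hull_x(t)=\emptyset\text{ for all }(s,t)\in A\},\\
Y_V(T,A)&=\{x\mid x_s\ne x_t\text{ for all siblings }(s,t)\in A\}.
\end{align*}
Precomposition makes $X_V$ a functor on $\cI_G^{\op}$. We write $V\sim W$ if $X_V$ and $X_W$ are equivalent in $\Fun(\cI_G^{\op},\cS)$.
\end{definition}

In the definition of $X_V$ it suffices to impose the condition on siblings. The spaces $Y_V(T,A)$ are complements of subspace arrangements. They are not functorial, but they compute the homotopy type of $X_V(T,A)$, as we now show.

For $0<r\le 1/2$, let $Z_r\subseteq X_V(T,A)$ be the set of those $x$ such that
\[
|x_{s'}-x_s|<r\,|x_s-x_t|\qquad\text{for all siblings }(s,t)\in A\text{ and all }s'\le s.
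\]
For $0<\varepsilon\le1$, let $h_\varepsilon$ be the linear automorphism of $\Map^G(T,V)$ that preserves $x_s$ for maximal $s$, and multiplies $x_s-x_{p(s)}$ by $\varepsilon^{d(s)}$ for the other $s$. It preserves $Y_V(T,A)$, and $h_1=\id$.

\begin{lemma}\label{lem:contract}
Let $Z\subseteq Y_V(T,A)$ be stable under all the $h_\varepsilon$, and suppose that every compact subset of $Y_V(T,A)$ is sent into $Z$ by some $h_\varepsilon$. Then $Z\hookrightarrow Y_V(T,A)$ is a weak equivalence. This applies to $X_V(T,A)$ and to every $Z_r$.
\end{lemma}
\begin{proof}
The maps $h_\varepsilon$ deform any map of pairs $(D^j,S^{j-1})\to(Y_V(T,A),Z)$ into $Z$, which proves the first claim.

Let $s$ have parent $p$, and let $s=s_0>s_1>\dots>s_j$ be a chain in which each term is the parent of the next. Then
\begin{equation}\label{eq:h}
h_\varepsilon(x)_{s_j}=h_\varepsilon(x)_p+\varepsilon^{d(s)}(z-x_p),\qquad
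z=\sum_{i<j}(\varepsilon^i-\varepsilon^{i+1})\,x_{s_i}+\varepsilon^jx_{s_j}.
\end{equation}
The point $z$ lies in $\hull_x(s)$, and it tends to $x_s$ as $\varepsilon\to0$, uniformly for $x$ in a compact set. Thus, up to a homothety common to all the children $s$ of $p$, the map $h_\varepsilon$ fixes $x_s$ and replaces $\hull_x(s)$ by a subset of itself that shrinks to $x_s$. Both hypotheses follow for $X_V(T,A)$ and for $Z_r$.
\end{proof}

\subsection{Direct sums and induction}

We next describe $X_{V\oplus W}$ and $X_{\Ind U}$ by colimit formulas. We use the following case of \cite[Theorem A.3.1]{HA}. Suppose that a space is covered by open sets that are indexed, in an order-reversing way, by a poset, and that for each point the indices of the sets containing it have a greatest element. Then the space is the homotopy colimit of these open sets.

\begin{construction}
Let $\cJ$ be the category of $G$-forests with two markings $(T,B,C)$, whose morphisms preserve each of them. The functor $u\colon\cJ\to\cI_G$ given by $u(T,B,C)=(T,B\cup C)$ is a cartesian fibration whose fibres are finite posets. The cartesian transport along $f$ is $(B,C)\mapsto(f^*B,f^*C)$.

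Let $\mathcal C$ be an $\infty$-category with finite products and finite colimits. For $X,X'\colon\cI_G^{\op}\to\mathcal C$, we define $X\boxtimes X'$ as the left Kan extension along $u^{\op}$ of $(T,B,C)\mapsto X(T,B)\times X'(T,C)$. It is computed on the fibres:
\[
(X\boxtimes X')(T,A)=\colim_{B\cup C=A}X(T,B)\times X'(T,C).
\]
This construction is functorial in $X$ and $X'$. Exchanging $B$ and $C$ gives a natural \emph{symmetry} $X\boxtimes X'\simeq X'\boxtimes X$. We will take for $\mathcal C$ the $\infty$-categories $\cS$, $\Pro(\cS)$ and $\CAlg_R^{\op}$. In the last case, $\boxtimes$ is a finite limit of tensor products over $R$.
\end{construction}

\begin{proposition}\label{prop:sum}
The inclusions $X_V(T,B)\times X_W(T,C)\subseteq X_{V\oplus W}(T,B\cup C)$ induce an equivalence $X_V\boxtimes X_W\simeq X_{V\oplus W}$ that is compatible with the symmetries.
\end{proposition}
\begin{proof}
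The inclusions are natural on $\cJ^{\op}$, so they define a map out of the Kan extension. Fix $(T,A)$, and let $Z$ be the union of the open sets $X_V(T,B)\times X_W(T,C)$ with $B\cup C=A$. For a point of $Z$, the greatest pair $(B,C)$ whose open set contains it consists of the blocks of $A$ whose two hulls are disjoint in $V$, respectively in $W$. Hence $(X_V\boxtimes X_W)(T,A)\simeq Z$.

The set $Z$ is stable under $h_\varepsilon$. On a compact subset of $Y_{V\oplus W}(T,A)$, there is $c>0$ such that any two marked siblings are at distance at least $c$ in one of the two summands. By \eqref{eq:h}, their hulls are disjoint in that summand after applying $h_\varepsilon$, for $\varepsilon$ uniformly small. Lemma \ref{lem:contract} now shows that $Z$ and $X_{V\oplus W}(T,A)$ are both weakly equivalent to $Y_{V\oplus W}(T,A)$.
\end{proof}

\begin{corollary}\label{cor:swap}
For every character $\lambda$, the symmetry of $X_\lambda\boxtimes X_\lambda$ is homotopic to the identity in $\Fun(\cI_G^{\op},\cS)$.
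\end{corollary}
\begin{proof}
The connected group $\mathrm{GL}_2(\CC)$ acts continuously on the diagram $X_{\lambda\oplus\lambda}$, and it contains the map that exchanges the two summands.
\end{proof}

\begin{proposition}\label{prop:closure}
The relation $\sim$ is preserved by direct sums and by induction from subgroups.
\end{proposition}
\begin{proof}
The case of sums is Proposition \ref{prop:sum}. Let $U$ be a representation of $N\le G$. We identify $\Ind_N^GU$ with the coinduced representation, so that $\Map^G(T,\Ind_N^GU)=\Map^N(T,U)$.

Consider the category of $G$-forests $T$ with an $N$-invariant marking $B$. The functor $(T,B)\mapsto(T,G\cdot B)$ to $\cI_G$ is a cartesian fibration, with transport $B\mapsto f^*B$. If two hulls are disjoint in $U$, then they and all their $G$-translates are disjoint in $\Ind_N^GU$. We thus have inclusions $X_U(T,B)\subseteq X_{\Ind U}(T,G\cdot B)$, and a natural map
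\[
\colim_{G\cdot B=A}X_U(T,B)\longrightarrow X_{\Ind U}(T,A).
\]
Two elements $s,t$ have different labels in $\Ind_N^GU$ exactly when $gs$ and $gt$ have different labels in $U$ for some $g\in G$. The proof of Proposition \ref{prop:sum} therefore applies without change, and this map is an equivalence. Its source depends only on the diagram $X_U$.
\end{proof}

\subsection{Recovering the operad}

Let $\Omega$ be the dendroidal category. A \emph{$G$-dendroidal space} is a functor $Z\colon\Omega^{\op}\to\mathrm{sSet}$ with an action of $G$. A map $Z\to Z'$ is a \emph{genuine equivalence} if $Z(T)^H\to Z'(T)^H$ is a weak equivalence for every subgroup $H$ and every tree $T$ with an action of $H$. We take singular complexes of topological spaces without mention. We need two known results.

First, let $\Omega_G$ be the full subcategory of $G$-dendroidal sets on the objects $G\times_H\Omega[T]$. Such an object corepresents $Z\mapsto Z(T)^H$, and this functor preserves filtered colimits and pushouts along monomorphisms. By Dwyer and Kan's form of Elmendorf's theorem \cite[Theorems 2.2 and 3.1]{DK}, the localization of $G$-dendroidal spaces at the genuine equivalences is therefore $\Fun(\Omega_G^{\op},\cS)$.

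Second, by Bonventre and Pereira \cite{BP2,BP3}, the dendroidal nerve of fibrant objects induces an equivalence from the homotopy category of simplicial coloured $G$-operads to that of complete $G$-dendroidal Segal spaces. The latter is a localization of $G$-dendroidal spaces in which the genuine equivalences are inverted. The weak equivalences of coloured $G$-operads are the maps that are graph equivalences on operations and are essentially surjective on $H$-fixed colours for all $H$.

\begin{proposition}\label{prop:operad}
If $V\sim W$, then $\cD_V\simeq\cD_W$.
\end{proposition}
\begin{proof}
The edges of a tree form a forest, with the root as maximal element. The morphisms of $\Omega$ preserve the order and the incomparability of edges. Marking all blocks thus defines a functor $\Omega_G\to\cI_G$.

For a tree $T$, let $Z_V(T)$ be the space of all maps $x$ from the edges of $T$ to $V$ such that incomparable edges have disjoint hulls. This is a $G$-dendroidal space, and its diagram of fixed points is the restriction of $X_V$ to $\Omega_G$. By the first result above, $Z_V$ and $Z_W$ are connected by genuine equivalences.

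We compare $Z_V$ with the nerve $N\cD_V(T)=\prod_v\cD_V(\mathrm{in}(v))$, where $v$ runs over the vertices of $T$. Let $Z'_V(T)$ be the space of labellings of the edges of $T$ by open balls in $V$, such that the balls are nested according to the order and incomparable edges have disjoint balls. There are natural equivariant maps
\[
N\cD_V\longleftarrow Z'_V\longrightarrow Z_V .
\]
The left map records the position of the incoming balls of each vertex relative to its outgoing ball. It is the projection from a product with the space $V\times\RR_{>0}$ of root balls, so it is a genuine equivalence.

The right map records the centres. By Lemma \ref{lem:contract}, the coordinates $x_{\mathrm{root}}$ and $x_s-x_{p(s)}$ give a weak equivalence
\[
Z_V(T)^H\longrightarrow\Bigl(V\times\prod_v\Conf_{\mathrm{in}(v)}(V)\Bigr)^H .
\]
Its composite with the right map is the product of the centre maps $\cD_V(\mathrm{in}(v))\to\Conf_{\mathrm{in}(v)}(V)$ and of the projection $V\times\RR_{>0}\to V$, up to rescaling each factor by a positive radius. So the right map is also a genuine equivalence.

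By the second result above, there is a span $\cD_V\leftarrow\mathcal Q\to\cD_W$ of weak equivalences of coloured $G$-operads. Essential surjectivity provides a $G$-fixed colour of $\mathcal Q$. The full suboperad on this colour maps to $\cD_V$ and to $\cD_W$ by graph equivalences.
\end{proof}

\section{Galois symmetries}\label{sec3}

In this section, $\lambda$ is a character of $G$. The space $Y_\lambda(T,A)$ is then either empty or the complement of a complex hyperplane arrangement. By Brieskorn's theorem \cite{Bri}, the ring $H^*(X_\lambda(T,A);\ZZ)$ is free of finite rank as a group. It is generated by the classes $e_{s,t}$ of degree one that are pulled back from $\CC^\times$ along the functions $x_s-x_t$, for siblings $(s,t)\in A$.

\subsection{Cochains of pro-spaces}

For a pro-space $Y=\{Y_i\}$, we put
\[
C^*(Y;\ZZ/m)=\colim_iC^*(Y_i;\ZZ/m),\qquad C^*(Y;\Ad)=\QQ\otimes\lim_mC^*(Y;\ZZ/m).
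\]
The second algebra lies in $\CAlg_{\Ad}$. If $Y$ is a space of finite type, it agrees with $C^*(Y;\QQ)\otimes\Ad$.

A map of pro-spaces is a \emph{cohomological equivalence} if it induces an isomorphism on $H^*(-;\FF_\ell)$ for every prime $\ell$. Such a map induces an equivalence on $C^*(-;\Ad)$. Cohomological equivalences are closed under finite colimits. By the K\"unneth formula, they are closed under finite products when all the pro-spaces involved are levelwise of finite type. This is the case for profinite spaces, that is, for pro-objects in $\pi$-finite spaces.

We write $\widehat\Pi(Z)$ for the profinite \'etale homotopy type of a scheme $Z$ \cite{AM,Hoy}. For a complex variety there is a natural map $Z(\CC)\to\widehat\Pi(Z)$, induced by the morphism from the analytic topos to the \'etale topos. We use Artin's comparison theorem in its relative form \cite[Expos\'e XVI, Th\'eor\`eme 4.1]{SGA4}: for a morphism $w$ of complex varieties, the \'etale and the analytic sheaves $R^iw_*\FF_\ell$ have the same stalks at complex points.

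\subsection{An \'etale model}

The condition that two hulls be disjoint is not algebraic. We replace it by the condition that the hulls be infinitely small compared with their distance, which can be expressed in the \'etale topology.

\begin{construction}
Let $(s,t)\in A$ be siblings. Let $P_{s,t}$ be the variety of maps $x\colon T_{\le s}\sqcup T_{\le t}\to\CC$ with $x_s\ne x_t$, modulo the affine transformations of $\CC$. It is an affine space defined over $\QQ$, with coordinates
\[
\frac{x_{s'}-x_s}{x_s-x_t}\quad(s'<s),\qquad\frac{x_{t'}-x_t}{x_t-x_s}\quad(t'<t).
\]
Its origin is the class of the maps that are constant on $T_{\le s}$ and on $T_{\le t}$. Let $P(T,A)$ be the product of the $P_{s,t}$ over the unordered pairs of marked siblings, and let $o$ be its origin. Restriction defines a morphism of varieties
\[
w\colon Y_\lambda(T,A)\longrightarrow P(T,A).
\]

Let $f\colon(T',A')\to(T,A)$ be a morphism. It sends a pair of marked siblings $(s',t')$ into the block of a unique pair $(s,t)$. Precomposition with $f$ maps the open subset $\{x_{f(s')}\ne x_{f(t')}\}$ of $P_{s,t}$ to $P_{s',t'}$. This subset contains the origin, and the origin is preserved. Over the intersection of these open subsets in $P(T,A)$, precomposition with $f$ also maps $Y_\lambda(T,A)$ to $Y_\lambda(T',A')$.

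We thus obtain a functor from $\cI_G^{\op}$ to the category of morphisms of varieties $Y\to P$ with a base point $o\in P$, where maps need only be defined over a Zariski neighbourhood of $o$. We define a diagram of profinite spaces by
\[
\Xh_\lambda(T,A)=\lim_{U}\widehat\Pi\bigl(Y_\lambda(T,A)\times_{P(T,A)}U\bigr),
\]
where $U$ runs over the cofiltered category of pointed \'etale neighbourhoods of $o$.
\end{construction}

\begin{proposition}\label{prop:galois}
There is a natural cohomological equivalence $X_\lambda\to\Xh_\lambda$. Every $\sigma\in\Aut(\CC)$ induces an equivalence of diagrams $\sigma_*\colon\Xh_\lambda\to\Xh_{\sigma\lambda}$, and on cohomology with coefficients in $\Zh$ we have $\sigma^*e_{s,t}=\chi(\sigma)\,e_{s,t}$.
\end{proposition}
\begin{proof}
Consider the pro-space $\{w^{-1}(O)\}$, where $O$ runs over the analytic neighbourhoods of $o$. It is functorial in $(T,A)$. The preimages of polydisks are the spaces $Z_r$. So, by Lemma \ref{lem:contract}, the natural inclusion $\{w^{-1}(O)\}\to X_\lambda(T,A)$ is an equivalence in $\Pro(\cS)$.

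A pointed \'etale neighbourhood of $o$ has a unique germ of pointed analytic section. This gives natural maps
\[
\{w^{-1}(O)\}_O\longrightarrow\{(Y_\lambda\times_PU)(\CC)\}_U\longrightarrow\Xh_\lambda(T,A).
\]
On $H^i(-;\FF_\ell)$, the composite induces the comparison map between the \'etale and the analytic stalks of $R^iw_*\FF_\ell$ at $o$. It is therefore a cohomological equivalence.

Applying $\sigma$ to all coordinates turns the equations $x_{gs}=\lambda(g)x_s$ into the equations $x_{gs}=\sigma\lambda(g)x_s$. Everything else in the construction is defined over $\QQ$. Hence $\sigma$ gives an isomorphism between the diagrams of pro-schemes attached to $\lambda$ and to $\sigma\lambda$. This isomorphism is not $\CC$-linear, but $\widehat\Pi$ depends only on the underlying scheme, and we obtain $\sigma_*$. The isomorphism commutes with the functions $x_s-x_t$ to the multiplicative group, on whose \'etale fundamental group $\sigma$ acts by $\chi(\sigma)$. This gives the formula for $\sigma^*e_{s,t}$.
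\end{proof}

\begin{corollary}\label{cor:cohomology}
The assignment $e_{s,t}\mapsto e_{s,t}$ defines an isomorphism between the diagrams of graded algebras $H^*(X_{\sigma\lambda};\QQ)$ and $H^*(X_\lambda;\QQ)$. Under this identification, $\sigma^*$ acts on $H^i(-;\Ad)$ by $\chi(\sigma)^i$.
\end{corollary}
\begin{proof}
The map given by $\chi(\sigma)^{-i}\sigma^*$ in degree $i$ is a natural isomorphism of $\Ad$-algebras that sends $e_{s,t}$ to $e_{s,t}$. It restricts to an isomorphism between the $\QQ$-subalgebras generated by these classes.
\end{proof}

\section{Formality and arithmetic gluing}\label{sec4}

\subsection{Two splitting lemmas}

In this subsection, $\cI$ is a small category, and all algebras have their cohomology in non-negative degrees. We regard the cohomology $H^*E$ of a diagram $E\colon\cI\to\CAlg_R$ as a diagram of algebras with zero differential. For $t\in R^\times$, we denote by $\gamma_t$ its automorphism that multiplies by $t^i$ in degree $i$.

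\begin{lemma}\label{lem:auto}
Let $R$ be a commutative $\QQ$-algebra, and let $t\in R^\times$ be such that $t^i-1$ is a unit for all $i\ge1$. Let $\delta$ be an automorphism of a diagram $E\colon\cI\to\CAlg_R$ that induces $\gamma_t$ on cohomology. Then there is an equivalence $\beta\colon H^*E\to E$ with $\delta\beta\simeq\beta\gamma_t$.
\end{lemma}
\begin{proof}
Consider the symmetric monoidal functor $\iota$ from $\NN$-graded objects of $D(R)$ to $\Fun(B\ZZ,D(R))$ that sends $(M_j)$ to $\bigoplus_jM_j$, with the automorphism that is $t^j$ on $M_j$. It has a lax symmetric monoidal right adjoint, which sends $(M,\delta)$ to $(\fib(\delta-t^j))_j$.

The graded objects whose $j$-th term has its cohomology in degrees $\le j$ are the connective part of a $t$-structure. They contain the unit and are closed under tensor products. Hence the connective cover $(M_j)\mapsto(\tau^{\le j}M_j)$ is lax symmetric monoidal as well. We obtain a diagram of graded commutative algebras $F$ with
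\[
F_j=\tau^{\le j}\fib(\delta-t^j\colon E\to E),
\]
and a map of diagrams of algebras with automorphism $\iota F\to(E,\delta)$.

On $H^iE$, the map $\delta-t^j$ is invertible if $i\ne j$ and zero if $i=j$. Thus $F_j\simeq H^jE[-j]$, and $\iota F\to E$ is an equivalence. Finally, $F$ is a diagram of algebras in the heart of the $t$-structure. The heart is the ordinary category of graded $R$-modules with the Koszul sign rule, so $F$ is the diagram $H^*E$ and $\iota F=(H^*E,\gamma_t)$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $E\colon\cI\to\CAlg_\QQ$ be a diagram and put $\cH=H^*E$. If $E\otimes\Ad\simeq\cH\otimes\Ad$ as diagrams in $\CAlg_\Ad$, then there is an equivalence $E\simeq\cH$ that induces the identity on cohomology.
\end{lemma}
\begin{proof}
Represent $E$ by a projectively cofibrant diagram of commutative differential graded algebras \cite[Propositions 1.3.4.25 and 7.1.4.11]{HA}. The hypothesis gives a map $f\colon E\to\cH\otimes\Ad$ whose $\Ad$-linear extension is a quasi-isomorphism.

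Let $\partial$ be the derivation of $\cH\otimes\Ad$ that multiplies by $i$ in degree $i$. The derivation $\partial f$ defines a section of the square-zero extension $E\ltimes(\cH\otimes\Ad)\to E$. The map
\[
E\ltimes(E\otimes\Ad)\longrightarrow E\ltimes(\cH\otimes\Ad)
\]
is a weak equivalence between fibrant objects over $E$, and $E$ is cofibrant. So the section lifts up to homotopy over $E$. The lift is a derivation $E\to E\otimes\Ad$ that induces $x\mapsto ix\otimes1$ on $H^i$. Compose it with a $\QQ$-linear retraction $\Ad\to\QQ$. We obtain a natural derivation $D\colon E\to E$ of degree zero, commuting with the differential, that acts by $i$ on $H^iE$.

For $j\ge0$, let $F_j=E\oplus\epsilon E$, with $\epsilon$ of degree one and with differential
\[
d(a+\epsilon b)=da+\epsilon\bigl((D-j)a-db\bigr).
\]
Since $D$ is a derivation, the product of $E\otimes\Lambda[\epsilon]$ defines chain maps $F_j\otimes F_{j'}\to F_{j+j'}$. The cohomology of $F_j$ is $H^jE$ in degrees $j$ and $j+1$, and it vanishes in the other degrees. The subcomplexes $\tau^{\le j}F_j$ are closed under products. We obtain maps of diagrams of algebras
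\[
E\longleftarrow\bigoplus_{j\ge0}\tau^{\le j}F_j\longrightarrow\bigoplus_{j\ge0}H^j(F_j)=\cH,
\]
where the left one sends $a+\epsilon b$ to $a$. Both are quasi-isomorphisms, and they induce the same map on cohomology.
\end{proof}

We call $t\in\Zh^\times$ \emph{generic} if $t^i-1\in\Ad^\times$ for all $i\ge1$. Every class in $(\ZZ/n)^\times$ contains a generic element. Indeed, choose each component $t_\ell$ of infinite order in $\ZZ_\ell^\times$, in the prescribed class if $\ell\mid n$, and a primitive root modulo $\ell$ otherwise. Then $t_\ell^i-1$ is never zero, and it is a unit of $\ZZ_\ell$ as soon as $\ell\nmid n$ and $\ell-1>i$.

\begin{proposition}\label{prop:formal}
For every character $\lambda$, there is an equivalence of diagrams $C^*(X_\lambda;\QQ)\simeq H^*(X_\lambda;\QQ)$ that induces the identity on cohomology.
\end{proposition}
\begin{proof}
Choose $\sigma$ such that $\chi(\sigma)$ is generic and congruent to $1$ modulo the order of $\lambda$, so that $\sigma\lambda=\lambda$. By Proposition \ref{prop:galois}, $\sigma$ acts on $C^*(\Xh_\lambda;\Ad)\simeq C^*(X_\lambda;\QQ)\otimes\Ad$, and it induces $\gamma_{\chi(\sigma)}$ on cohomology. Apply Lemma \ref{lem:auto}, and then Lemma \ref{lem:descent}.
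\end{proof}

\subsection{Arithmetic triples}

We put the arithmetic square in a form that is functorial in the data at our disposal.

\begin{definition}
An \emph{arithmetic triple} $(Y,E,\varphi)$ consists of a pro-space $Y$, an algebra $E\in\CAlg_\QQ$, and a map $\varphi\colon E\otimes\Ad\to C^*(Y;\Ad)$ in $\CAlg_\Ad$. A morphism $(Y,E,\varphi)\to(Y',E',\varphi')$ consists of maps $Y\to Y'$ and $E'\to E$, together with a homotopy making them compatible with $\varphi$ and $\varphi'$.
\end{definition}

Let $Y^\wedge_\ell$ be the $\ell$-profinite completion of $Y$, and put $M(Y)=\prod_\ell\Map(*,Y^\wedge_\ell)$. The functor $M$ inverts cohomological equivalences \cite[Section 3.3]{DAG}. A point of $M(Y)$ gives an augmentation of $\lim_jC^*(Y;\ZZ/\ell^j)$ for each $\ell$, and hence an augmentation of $C^*(Y;\Ad)$. Using $\varphi$, we obtain a map $M(Y)\to\Map_{\CAlg_\QQ}(E,\Ad)$ that is natural in the triple. The \emph{realization} of the triple is the space
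\[
|Y,E,\varphi|=M(Y)\times_{\Map_{\CAlg_\QQ}(E,\Ad)}\Map_{\CAlg_\QQ}(E,\QQ).
\]

\begin{lemma}\label{lem:square}
Let $X$ be a space of finite type that is empty or simply connected, and let $X\to Y$ be a cohomological equivalence. Let $\varphi$ be the resulting equivalence $C^*(X;\QQ)\otimes\Ad\simeq C^*(Y;\Ad)$. Then the natural map $X\to|Y,C^*(X;\QQ),\varphi|$ is an equivalence.
\end{lemma}
\begin{proof}
We may assume that $Y=X$, and that $X$ is not empty. The statement is then Sullivan's arithmetic square \cite{Sul74,Sul77}. The three spaces in the fibre product are simply connected, with homotopy groups $\pi_iX\otimes\Zh$, $\pi_iX\otimes\Ad$ and $\pi_iX\otimes\QQ$. The maps between these groups are the evident ones. To see this, pass to the $(i-1)$-connected cover of $X$ and then to $K(\pi_iX,i)$, where it holds by construction. The lemma follows from the exact sequence $0\to\ZZ\to\Zh\oplus\QQ\to\Ad\to0$, which remains exact after tensoring with $\pi_iX$.
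\end{proof}

\subsection{The exchange relation}

We can now prove the result on which the classification rests.

\begin{theorem}\label{thm:exchange}
Let $\lambda$ be a character of $G$ of order $n$, and let $a,b,k$ be prime to $n$. Then $\lambda^a\oplus\lambda^{bk}\sim\lambda^{ak}\oplus\lambda^b$.
\end{theorem}
\begin{proof}
Put $\mu=\lambda^a$ and $\nu=\lambda^b$. Choose $\sigma\in\Aut(\CC)$ such that $t=\chi(\sigma)$ is generic and congruent to $k$ modulo $n$. By Proposition \ref{prop:sum}, we have to show that
\[
X_\mu\boxtimes X_{\sigma\nu}\simeq X_{\sigma\mu}\boxtimes X_\nu .
\]
Below, $\rho$ and $\rho'$ denote Galois conjugates of $\lambda$.

\emph{Step 1: the triples.}
By Corollary \ref{cor:cohomology}, the diagrams $H^*(X_\rho;\QQ)$ are all identified with a single diagram $\cH$. We put $\cH_\Ad=\cH\otimes\Ad$. By Proposition \ref{prop:formal}, we can choose equivalences $\cH\simeq C^*(X_\rho;\QQ)$ that induce these identifications. Together with Proposition \ref{prop:galois}, they give equivalences
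\[
\varphi_\rho\colon\cH_\Ad\longrightarrow C^*(\Xh_\rho;\Ad).
\]
Let $\mathbf T(\rho,\rho')$ be the diagram of arithmetic triples formed by $\Xh_\rho\boxtimes\Xh_{\rho'}$, by $\cH\boxtimes\cH$, and by the composite
\[
\cH_\Ad\boxtimes\cH_\Ad\xrightarrow{\varphi_\rho\boxtimes\varphi_{\rho'}}C^*(\Xh_\rho;\Ad)\boxtimes C^*(\Xh_{\rho'};\Ad)\longrightarrow C^*(\Xh_\rho\boxtimes\Xh_{\rho'};\Ad).
\]
The second map is the K\"unneth map, which is natural in the two diagrams of pro-spaces.

We claim that the realization of $\mathbf T(\rho,\rho')$ is $X_\rho\boxtimes X_{\rho'}$. Since $\boxtimes$ is a finite colimit of products, the map $X_\rho\boxtimes X_{\rho'}\to\Xh_\rho\boxtimes\Xh_{\rho'}$ is a cohomological equivalence. For the same reason, $C^*(X_\rho\boxtimes X_{\rho'};\QQ)\simeq\cH\boxtimes\cH$, compatibly with the composite above. By Lemma \ref{lem:square}, it remains to check that each $Y_{\rho\oplus\rho'}(T,A)$ is empty or simply connected, since these spaces have finite type.

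The linear form $x_s-x_t$ vanishes identically on $\Map^G(T,\rho)$ if and only if it does so on $\Map^G(T,\rho')$, because $\rho$ and $\rho'$ are conjugate. If this happens for some pair of marked siblings, then the space is empty. Otherwise it is the complement of finitely many linear subspaces of real codimension four, and so it is simply connected. This proves the claim.

\emph{Step 2: the obstruction.}
It now suffices to show that $\mathbf T(\mu,\sigma\nu)$ and $\mathbf T(\sigma\mu,\nu)$ are equivalent diagrams of triples. On pro-spaces we take the equivalence
\[
\sigma_*\boxtimes\sigma_*^{-1}\colon\Xh_\mu\boxtimes\Xh_{\sigma\nu}\longrightarrow\Xh_{\sigma\mu}\boxtimes\Xh_\nu ,
\]
and on rational algebras we take the identity of $\cH\boxtimes\cH$. Put
\[
\delta_\rho=\varphi_\rho^{-1}\circ\sigma^*\circ\varphi_{\sigma\rho}\in\pi_0\Aut(\cH_\Ad),
\]
where automorphisms are taken in $\Fun(\cI_G,\CAlg_\Ad)$. By the naturality of the K\"unneth map, our two equivalences extend to an equivalence of diagrams of triples as soon as
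\begin{equation}\label{eq:obstruction}
\delta_\mu\boxtimes\delta_\nu^{-1}=1\qquad\text{in }\pi_0\Aut(\cH_\Ad\boxtimes\cH_\Ad).
\end{equation}

\emph{Step 3: the obstruction vanishes.}
By Corollary \ref{cor:cohomology}, both $\delta_\mu$ and $\delta_\nu$ induce $\gamma_t$ on cohomology. Since $t$ is generic, Lemma \ref{lem:auto} shows that each of them is conjugate to $\gamma_t$ in the group $\pi_0\Aut(\cH_\Ad)$. In particular, they are conjugate to each other.

Consider the homomorphism
\[
\theta\colon\pi_0\Aut(\cH_\Ad)\longrightarrow\pi_0\Aut(\cH_\Ad\boxtimes\cH_\Ad),\qquad\theta(\delta)=\delta\boxtimes\id .
\]
The equivalence $\cH_\Ad\boxtimes\cH_\Ad\simeq C^*(X_\lambda\boxtimes X_\lambda;\Ad)$ is compatible with the symmetries. By Corollary \ref{cor:swap}, the symmetry of $\cH_\Ad\boxtimes\cH_\Ad$ is therefore homotopic to the identity. Conjugation by the symmetry turns $\delta\boxtimes\id$ into $\id\boxtimes\delta$, so $\theta(\delta)=\id\boxtimes\delta$ for every $\delta$.

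Since $\delta\boxtimes\id$ commutes with $\id\boxtimes\delta'$, the image of $\theta$ is abelian. Hence $\theta(\delta_\mu)=\theta(\delta_\nu)$, and $\delta_\mu\boxtimes\delta_\nu^{-1}=\theta(\delta_\mu)\theta(\delta_\nu)^{-1}=1$. This is \eqref{eq:obstruction}.
\end{proof}

\section{Classification of little disks operads}\label{sec5}

We will use repeatedly that $\cD_V\simeq\cD_W$ implies $S(V)\simeq_GS(W)$. Indeed, $\cD_V(2)\simeq\Conf_2(V)\simeq S(V)$ as $G$-spaces, and a graph equivalence is a weak equivalence on the $H$-fixed binary operations for every $H\le G$.

\subsection{Arbitrary finite groups}

\begin{theorem}\label{thm:general}
Let $\lambda$ be a character of a subgroup $N\le G$, and let $a,b,k$ be prime to the order of $\lambda$. For every representation $U$ of $G$,
\[
\cD_{U\oplus\Ind_N^G(\lambda^{a}\oplus\lambda^{bk})}\simeq\cD_{U\oplus\Ind_N^G(\lambda^{ak}\oplus\lambda^{b})}.
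\]
\end{theorem}
\begin{proof}
Apply Theorem \ref{thm:exchange} to the group $N$, and then Propositions \ref{prop:closure} and \ref{prop:operad}.
\end{proof}

The group $\Gamma=(\ZZ/|G|)^\times$ acts on the complex representation ring $R(G)$ by Galois conjugation. Let $I\subseteq\ZZ[\Gamma]$ be the augmentation ideal.

\begin{corollary}\label{cor:stable}
Let $V$ and $W$ be complex representations of $G$ with $V-W\in I^2R(G)$. Then $\cD_{V\oplus U}\simeq\cD_{W\oplus U}$ for some complex representation $U$.
\end{corollary}
\begin{proof}
By Brauer's induction theorem, $I^2R(G)$ is generated as a group by the elements
\[
(1-k)(1-b)\Ind_N^G\lambda=\Ind_N^G(\lambda\oplus\lambda^{bk})-\Ind_N^G(\lambda^k\oplus\lambda^b),\qquad k,b\in\Gamma .
\]
By Theorem \ref{thm:exchange} and Proposition \ref{prop:closure}, we can therefore write $V-W=U'-U$ with $U'\sim U$. Then $V\oplus U\cong W\oplus U'\sim W\oplus U$, and Proposition \ref{prop:operad} applies.
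\end{proof}

\begin{corollary}\label{cor:determine}
The implication $\cD_V\simeq\cD_W\Rightarrow V\cong W$ holds for all representations of $G$ if and only if every real representation of $G$ has a rational-valued character.
\end{corollary}
\begin{proof}
If $\cD_V\simeq\cD_W$, then $\dim V^H=\dim W^H$ for all $H$. By Artin's induction theorem, these dimensions determine a rational-valued character. This proves one direction.

Conversely, let $R$ be a real representation whose character is moved by some $k\in\Gamma$. Since $k$ acts with finite order, the class $(1-k)^2(R\otimes\CC)$ is non-zero. Its character is real-valued, so its underlying real virtual representation is also non-zero. Writing it as $V-W$, Corollary \ref{cor:stable} gives two non-isomorphic real representations with equivalent operads.
\end{proof}

\subsection{Nilpotent groups}\label{sub:nil}

Let $C$ be a cyclic group of order $n$ with a faithful character $\lambda$. For a representation $V$ of $C$, let $V^{\fa}$ be the sum of its faithful irreducible summands. If $n\ge3$, then $V^{\fa}\cong\lambda^{a_1}\oplus\dots\oplus\lambda^{a_r}$, where the $a_i\in(\ZZ/n)^\times$ are unique up to order and sign.

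\begin{definition}
Two representations $V$ and $W$ of $C$ have \emph{the same type} if $\dim V^{\fa}=\dim W^{\fa}$ and if, when $n\ge3$, the products $a_1\cdots a_r$ for $V$ and for $W$ agree up to sign.
\end{definition}

\begin{lemma}\label{lem:type1}
If $V$ and $W$ have the same type, then $V^{\fa}\sim W^{\fa}$ as representations of any group that surjects onto $C$.
\end{lemma}
\begin{proof}
If $n\le2$, the two representations are isomorphic. Otherwise, Theorem \ref{thm:exchange} gives $\lambda^{a}\oplus\lambda^{b}\sim\lambda\oplus\lambda^{ab}$. For $r\ge1$, Proposition \ref{prop:closure} then yields
\[
\lambda^{a_1}\oplus\dots\oplus\lambda^{a_r}\sim\lambda^{\oplus(r-1)}\oplus\lambda^{a_1\cdots a_r}.
\]
Moreover, $\lambda^{a}\cong\lambda^{-a}$ as real representations.
\end{proof}

The next lemma is classical \cite{Kaw,tD}. We include its short proof.

\begin{lemma}\label{lem:type2}
If $\Sigma^\infty S^V\simeq\Sigma^\infty S^W$ as genuine $C$-spectra, then $V$ and $W$ have the same type.
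\end{lemma}
\begin{proof}
We use induction on $n$. The representation $V$ is the sum, over $H\le C$, of the representations $(V^H)^{\fa}$ of $C/H$. Taking geometric fixed points and using the induction hypothesis, we see that $V^H$ and $W^H$ have the same type for $H\ne1$. By Lemma \ref{lem:type1} and Proposition \ref{prop:operad}, the corresponding summands of $V$ and $W$ have equivalent spheres. Representation spheres are invertible, so we may cancel these summands and assume that $V=V^{\fa}$ and $W=W^{\fa}$. The dimensions agree, which settles the case $n\le2$.

For $n\ge 3$, write $V=\bigoplus\lambda^{a_i}$ and $W=\bigoplus\lambda^{b_i}$, and choose positive integers $c_i$ with $c_ib_i\equiv a_i$ modulo $n$. The maps $z\mapsto z^{c_i}$ give a $C$-map $S^W\to S^V$ of degree $c=\prod c_i$. It is the identity of $S^0$ on $H$-fixed points for $H\ne1$. Composing it with the given equivalence, we obtain an element $x$ of the Burnside ring of $C$ whose marks are $x_1=\pm c$ and $x_H=\pm1$ for $H\ne1$. For $H\le H'$, the marks satisfy
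\[
\sum_{gH\in H'/H}x_{\langle g,H\rangle}\equiv0\pmod{|H'/H|}.
\]
Apply this with $H\ne1$ and with $|H'/H|$ equal to an odd prime or to $4$. It shows that, for $H\neq 1$, the sign $x_H$ depends only on the parity of the index $[C:H]$.

If $n$ is even and $C'$ is the subgroup of index two, then $1-[C/C']$ has mark $-1$ at the subgroups of even index and mark $1$ at the others. After multiplying $x$ by this unit and by $-1$ if necessary, we may assume that $x_H=1$ for all $H\ne1$. The congruence for $H=1$ and $H'=C$ then reads $x_1\equiv1$ modulo $n$. Hence $c\equiv\pm1$, as required.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be a nilpotent group whose Sylow $2$-subgroup is abelian. For representations $V$ and $W$ of $G$, the following are equivalent:
\begin{enumerate}
\item $\cD_V\simeq\cD_W$;
\item $S(V)$ and $S(W)$ are $G$-homotopy equivalent;
\item $\Sigma^\infty S^V\simeq\Sigma^\infty S^W$ as genuine $G$-spectra.
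\end{enumerate}
\end{theorem}
\begin{proof}
We have seen that (1) implies (2), and (2) implies (3) by suspension. Assume (3).

Every irreducible complex representation $U$ of $G$ has the form $\Ind_N^G\lambda$, for a character $\lambda$ whose values generate the same field as the character of $U$. For $p$-groups with $p$ odd, this is a theorem of Roquette \cite{Roq}; see also \cite{Ford}. For abelian groups it is trivial. It passes to direct products, and hence holds for $G$.

Let $K$ be the kernel of $\lambda$, and let $n=|N/K|$. By the equality of the two fields, the representations $\Ind_N^G\lambda^a$, for $a\in(\ZZ/n)^\times$, are the distinct Galois conjugates of $U$. Let $V(U)$ be the summand of $V$ whose complexification is the sum of the isotypic components of these conjugates. By Frobenius reciprocity, the multiplicity of $\Ind_N^G\lambda^a$ in $V\otimes\CC$ is the multiplicity of $\lambda^a$ in $V^K\otimes\CC$. It follows that
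\[
V(U)\cong\Ind_N^G\bigl((V^K)^{\fa}\bigr),
\]
where $V^K$ is viewed as a representation of the cyclic group $N/K$. The same formula holds for $W$.

Restrict the equivalence of (3) to $N$ and take geometric $K$-fixed points. By Lemma \ref{lem:type2}, $V^K$ and $W^K$ have the same type. Lemma \ref{lem:type1} and Proposition \ref{prop:closure} give $V(U)\sim W(U)$. Summing over the Galois orbits of irreducible representations, we obtain $V\sim W$, and Proposition \ref{prop:operad} gives (1).
\end{proof}

\begin{remark}\label{rem:models}
Taking graph fixed points turns a $G$-operad into a genuine operad \cite{BP1}, or into a simplicial parametrized operad over the orbit category \cite{NS,Marc}. The operadic nerve then produces a $G$-$\infty$-operad \cite{Bon,NS}. These constructions send graph equivalences to equivalences, so (1) implies that the objects associated with $V$ and $W$ are equivalent in each model. Conversely, in each model the binary operations give the presheaf $G/H\mapsto S(V)^H$ on the orbit category, so an equivalence there implies (2). Theorem \ref{thm:main} thus holds in all these models, without any appeal to a comparison between them.
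\end{remark}

\subsection{Consequences}

We end with two applications whose statements involve no parametrized homotopy theory.

\begin{corollary}\label{cor:lens}
If $L$ and $L'$ are homotopy equivalent lens spaces, then $\Conf_k(L\times\RR)$ and $\Conf_k(L'\times\RR)$ are $\Sigma_k$-homotopy equivalent for every $k$.
\end{corollary}
\begin{proof}
We may assume that the lens spaces have dimension at least three and non-trivial fundamental group $C$. Identifying their fundamental groups by the homotopy equivalence, we can write $L=S(V)/C$ and $L'=S(W)/C$ with $S(V)\simeq_CS(W)$. By Theorem \ref{thm:main}, $\cD_V\simeq\cD_W$.

Consider the graph subgroup of $C\times\Sigma_{k|C|}$ defined by the free $C$-set $C\times\{1,\dots,k\}$. Its fixed points in $\cD_V(k|C|)$ are equivalent to the space of equivariant injections $C\times\{1,\dots,k\}\to V$. The group $C\wr\Sigma_k$ acts freely on this space, and the quotient by $C^k$ is $\Conf_k(L\times\RR)$. A zigzag of graph equivalences induces a zigzag of $C\wr\Sigma_k$-equivariant weak equivalences on these fixed points. Take homotopy orbits for $C^k$, and use that $\Sigma_k$ acts freely on configuration spaces.
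\end{proof}

\begin{example}
Let $\Aut(E_d)$ be the space of derived automorphisms of the non-equivariant little $d$-disks operad. For $d\ge4$ and every prime $p\ge5$, the Pontryagin class $p_1\in H^4(BO(d);\FF_p)$ is not pulled back from $B\Aut(E_d)$.

To see this, let $\lambda$ be a faithful character of $C_p$, and choose $c$ with $2c\equiv1$ modulo $p$. By Theorem \ref{thm:general}, the representations $\lambda\oplus\lambda\oplus\RR^{d-4}$ and $\lambda^2\oplus\lambda^c\oplus\RR^{d-4}$ define homotopic maps $BC_p\to B\Aut(E_d)$. Their first Pontryagin classes are $2u^2$ and $(4+c^2)u^2$, where $u=c_1(\lambda)$. The difference is $9c^2u^2$, which is non-zero.
\end{example}

For a general finite group we have obtained only the sufficient conditions of Theorem \ref{thm:general} and Corollary \ref{cor:stable}. Our method needs complex characters. It does not compare, for instance, direct sums of two real two-dimensional representations of a dihedral group.

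\begin{question}
Does $S(V)\simeq_GS(W)$ imply $\cD_V\simeq\cD_W$ for every finite group $G$?
\end{question}

\end{document}
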